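\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\iS}[1]{\int_{\S^d}#1\,d\mu}
\newcommand{\T}{\mathsf T}

\title[Antipodal vs.\ axial symmetry]{Entropies and interpolation inequalities on the sphere:\\ antipodal \emph{vs.}\ axial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Symmetric rearrangement reduces many variational problems on the sphere to one variable, but it is not compatible with antipodal symmetry. We give a substitute. It shows that, in any dimension, all minimizers of a free energy made of a Boltzmann or fast diffusion entropy and of an attractive kernel with nonnegative Taylor coefficients are axially symmetric. In particular the minimizers of Onsager's functional for hard rods are uniaxial, as has been assumed since 1949. We also identify the optimal constant in the interpolation inequalities for antipodally symmetric functions with that of a one-dimensional inequality. This holds on $\S^2$ for all exponents, including the logarithmic Sobolev inequality, and for some exponents in dimensions $3$, $4$ and $5$. In the other cases we obtain it under additional reflection symmetries.
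\end{abstract}

\maketitle

\section{Introduction}

Let $d\mu$ be the uniform probability measure on $\S^d\subset\R^{d+1}$, $d\ge2$, and let $\|\cdot\|_p$ be the norm of $\mathrm L^p(\S^d,d\mu)$. We start from the family of inequalities
\begin{equation}\label{GNS}
\|\nabla u\|_2^2\ge\Lambda\,\mathcal E_p[u]\,,\qquad\mathcal E_p[u]:=\frac{\|u\|_p^2-\|u\|_2^2}{p-2}\,,
\end{equation}
where $1<p<2^*$, with $2^*=2d/(d-2)$ if $d\ge3$ and $2^*=\infty$ if $d=2$. For $p=2$ we set $\mathcal E_2[u]:=\frac12\iS{u^2\log(u^2/\|u\|_2^2)}$. On the whole of $\mathrm H^1(\S^d)$ the best constant is $\Lambda=d$, see~\cite{BVV,Beckner}. Symmetric rearrangement shows that it is enough to consider \emph{axially symmetric} functions, that is, functions of $z=x\cdot e$ for some $e\in\S^d$.

J.~Dolbeault, M.J.~Esteban and M.~Loss proved in~\cite{DEL}, by flow methods, that the constant improves for functions which are \emph{even}, or antipodally symmetric: $u(-x)=u(x)$. They left its optimal value open. In this class even the reduction to one variable is lost. Rearrangement on $\S^d$ destroys the symmetry, and it cannot be performed on the projective space either, because large balls are not isoperimetric there.

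The same obstacle appears in a much older problem. In the theory of the isotropic--nematic transition of L.~Onsager~\cite{Onsager}, the orientations of thin hard rods are distributed according to a probability density $\rho$ on $\S^2$ which minimizes
\begin{equation}\label{Onsager}
\mathcal F_\beta[\rho]:=\int\rho\log\rho\,d\mu+\frac\beta2\iint\sqrt{1-(x\cdot y)^2}\,\rho(x)\,\rho(y)\,d\mu(x)\,d\mu(y)\,,
\end{equation}
where $\beta>0$ is proportional to the concentration. Onsager used axially symmetric trial functions, and this symmetry has been a standing assumption in computations of the transition. To our knowledge, it had not been proved.

Our main result establishes this symmetry, in any dimension and for a large class of entropies and kernels. The same method identifies the optimal constant of~\eqref{GNS} for even functions on $\S^2$, and in some cases of higher dimension. We decompose a function according to its parities in the coordinates of an orthonormal frame and replace each component by its absolute value on one orthant. This preserves evenness. In a single frame it yields only a sign condition on optimizers, but the sign condition \emph{in all frames} forces axial symmetry.

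Taking absolute values of Fourier coefficients goes back to the majorant property of Hardy and Littlewood~\cite{HL}. It has been turned into a tool for symmetry in $\R^d$, for even integer exponents, in~\cite{LS,BLS}. The positivity that we use in Section~\ref{Sec:Free} is of the same kind as in Griffiths' first inequality for ferromagnets~\cite{Griffiths}. What we add is the use of the reflection groups of all frames at once (Proposition~\ref{Prop:axis}), and a majorant inequality for non-integer exponents (Lemma~\ref{Lem:finite}).

\section{Free energies and functional inequalities}\label{Sec:Results}

Let $\rho=\rho_{\rm ac}\,\mu+\rho_{\rm s}$ be the Lebesgue decomposition of a probability measure on $\S^d$. We consider the entropies
\[
\mathcal S_m[\rho]:=\frac1{1-m}\Big(1-\iS{\rho_{\rm ac}^m}\Big)\quad\mbox{if }0<m<1\,,\qquad\mathcal S_1[\rho]:=\iS{\rho_{\rm ac}\log\rho_{\rm ac}}\,,
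\]
with $\mathcal S_1[\rho]=+\infty$ if $\rho_{\rm s}\neq0$. They are nonnegative. They are the entropies of~\eqref{GNS}, since $\mathcal S_{2/p}[\,|u|^p\mu]=p\,\mathcal E_p[u]$ if $p\ge2$ and $\|u\|_p=1$. The \emph{free energy} is
\[
\mathcal F[\rho]:=\mathcal S_m[\rho]-\frac12\iint k(x\cdot y)\,d\rho(x)\,d\rho(y)\,,
\]
and we assume that
\begin{equation}\label{H}
k(t)=\sum_{j\ge0}c_j\,t^j\,,\qquad c_j\ge0\,,\qquad\sum_{j\ge0}c_j<\infty\,.
\end{equation}
By~\cite{Schoenberg}, these are the continuous kernels which are positive definite on the spheres of all dimensions. They need not be monotone on $[-1,1]$, which is what the Riesz rearrangement inequality would require.

\begin{thm}\label{Thm:Free}
Let $d\ge2$, $m\in(0,1]$, and assume~\eqref{H}. Then $\mathcal F$ attains its minimum on the probability measures, and every minimizer is axially symmetric. More precisely, if $\rho\neq\mu$ is a minimizer, there is $e\in\S^d$ such that $\rho_{\rm s}$ is carried by $\{-e,e\}$ and $\rho_{\rm ac}(x)=R(x\cdot e)$, where
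\[
R(z')<R(z)\quad\mbox{whenever}\quad|z'|<z<1\,.
\]
\end{thm}

The kernel $k(t)=\beta\,(1-\sqrt{1-t^2})$ satisfies~\eqref{H}, and $\mathcal F_\beta=\mathcal F+\beta/2$ for $m=1$. We obtain the following result.

\begin{cor}\label{Cor:Onsager}
For any $d\ge2$ and $\beta>0$, a minimizer of Onsager's functional~\eqref{Onsager} on $\S^d$ is either constant or of the form $R(x\cdot e)$, with $R$ even, continuous and increasing on $[0,1]$. In particular the transition point, that is, the largest $\beta$ such that $\mathcal F_\beta[\rho]\ge\mathcal F_\beta[1]$ for all $\rho$, is determined by axially symmetric densities.
\end{cor}

In the language of liquid crystals, equilibria are isotropic or prolate uniaxial. No biaxial, oblate or cubatic state is a minimizer, at any concentration.

\medskip We come back to~\eqref{GNS}. Let $\mathcal Q_p[u]:=\|\nabla u\|_2^2/\mathcal E_p[u]$, and let $\Lambda(p,d)$ be its infimum over the non-constant even functions of $\mathrm H^1(\S^d)$. Its counterpart for the ultraspherical operator is
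\[
\lambda(p,d):=\inf\Big\{\frac{\int_{-1}^1|U'|^2\,(1-z^2)\,d\nu_d}{\mathcal E_p[U]}\;:\;U\mbox{ non-constant},\ U(-z)=U(z)\Big\}\,.
\]
Here $d\nu_d$ is the probability measure proportional to $(1-z^2)^{d/2-1}dz$, and $\mathcal E_p[U]$ is computed with $d\nu_d$. Clearly $\Lambda(p,d)\le\lambda(p,d)$.

\begin{thm}\label{Thm:GNS}
Let $d\ge2$ and $1<p<2^*$. Both infima are attained, and $\lambda(p,d)<2\,(d+1)$.
\begin{enumerate}
\item[(i)] Assume that
\begin{equation}\label{range}
d=2\,,\qquad\mbox{or}\qquad d=3\mbox{ and }p\ge3\,,\qquad\mbox{or}\qquad p=3\,.
\end{equation}
Then $\Lambda(p,d)=\lambda(p,d)$. Every positive optimizer for $\Lambda(p,d)$ is an increasing function of $|x\cdot e|$ for some $e\in\S^d$. If $p\ge2$, all optimizers are positive up to a sign.
\item[(ii)] For all $d$ and $p$, $\lambda(p,d)$ is the optimal constant in~\eqref{GNS} for even functions which are also symmetric with respect to $d-2$ mutually orthogonal hyperplanes.
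\end{enumerate}
\end{thm}

Let us compare these statements with earlier work.

\smallskip\noindent$\bullet$ For the Maier--Saupe kernel $k(t)=\beta\,t^2$, with $m=1$ and $d=2$, the problem is finite dimensional and all critical points are axially symmetric~\cite{FS,LZZ}. For Onsager's kernel, the bifurcations from the constant were studied in~\cite{KR,Vollmer}. J.M.~Ball showed in~\cite{Ball} that this kernel has critical points without axial symmetry. Hence Corollary~\ref{Cor:Onsager} cannot follow from a rigidity result for the Euler--Lagrange equation.

\smallskip\noindent$\bullet$ The estimate of~\cite{DEL} reads
\[
\Lambda(p,d)\ge d\,\Big(1+\frac{(d+2)\,(2d-(d-2)\,p)}{d\,(d+2)+p-1}\Big)\,.
\]
It is asked there whether the rate of the asymptotic regime, which is $2\,(d+1)$ for even functions, gives the optimal constant. The negative answer and the existence of optimizers in Theorem~\ref{Thm:GNS} rely on a classical argument of O.~Rothaus~\cite{Rothaus}. The new assertions are (i) and (ii).

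\smallskip\noindent$\bullet$ The critical cases have been solved. C.~Gui and A.~Moradifam~\cite{GM} proved the Chang--Yang conjecture on $\S^2$, and its analogue in higher dimensions is established in~\cite{GLWY}. For $p=2^*$ and $d\ge3$, J.~Wei, Z.~Yan and Z.~Ye obtained the sharp inequality for even functions~\cite{WYY1} and under a center of mass condition~\cite{WYY2}. There, equality holds only for constants. For $p<2^*$ the optimizers are non-constant and not explicit, so a symmetry argument is needed.

\section{The folding operator}\label{Sec:Folding}

Let $P$ be a subspace of $\R^{d+1}$ of dimension $n\ge3$. Except in the proof of Theorem~\ref{Thm:GNS}~(ii), $P$ will be the whole space. A \emph{frame} is an orthonormal basis $(\omega_1,\dots,\omega_n)$ of $P$. It defines coordinates $x_i=x\cdot\omega_i$ and an open orthant
\[
\Omega:=\{x\in\S^d\,:\,x_1>0,\dots,x_n>0\}\,.
\]
The group $\Gamma=\{-1,1\}^n$ acts by $x_i\mapsto s_i\,x_i$, and trivially on $P^\perp$. Its characters are $\chi_S(s)=\prod_{i\in S}s_i$ for $S\subset\{1,\dots,n\}$. The \emph{components} of a function $u$ are
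\[
u_S(x):=2^{-n}\sum_{s\in\Gamma}\chi_S(s)\,u(sx)\,,\qquad\mbox{so that}\qquad u(sx)=\sum_S\chi_S(s)\,u_S(x)\,.
\]
The function $u_S$ is odd in $x_i$ if $i\in S$, and even in $x_i$ otherwise. We define the \emph{folded} function $\T u$ by
\[
\T u(sx):=\sum_S\chi_S(s)\,|u_S(x)|\qquad\forall\,x\in\Omega\,,\ s\in\Gamma\,.
\]

\begin{lemma}\label{Lem:T}
If $u\in\mathrm H^1(\S^d)$, then $\T u\in\mathrm H^1(\S^d)$, $\|\T u\|_2=\|u\|_2$ and $\|\nabla\T u\|_2\le\|\nabla u\|_2$. If $u$ is invariant under $(-1,\dots,-1)\in\Gamma$, or under an isometry of $P^\perp$, then so is $\T u$.
\end{lemma}

\begin{proof}
Components with different parities are orthogonal in $\mathrm L^2$, and so are their gradients. We have $(\T u)_S=|u_S|\prod_{i\in S}\operatorname{sign}x_i$. Hence $\T$ preserves the $\mathrm L^2$ norm and is $1$-Lipschitz on $\mathrm L^2$. If $u$ is Lipschitz, then $u_S$ vanishes on $\{x_i=0\}$ for $i\in S$. So $(\T u)_S$ is Lipschitz and $|\nabla(\T u)_S|=|\nabla u_S|$ a.e. The general case follows by density and lower semicontinuity. Invariance under $(-1,\dots,-1)$ means that $u_S=0$ whenever $S$ has odd cardinality, which is preserved. Isometries of $P^\perp$ commute with $\T$.
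\end{proof}

\begin{lemma}\label{Lem:axis}
Let $u\in\mathrm L^2(\S^d)$ and let $e\in P$ be a unit vector. Assume that
\begin{equation}\label{pos}
u_S\ge0\quad\mbox{a.e. in }\Omega\qquad\forall\,S\neq\emptyset
\end{equation}
in every frame such that $e\in\Omega$. Then~\eqref{pos} holds in every frame such that $e\in\overline\Omega$, and $u$ is invariant under the isometries of $P$ which fix $e$.
\end{lemma}

\begin{proof}
The first assertion follows by passing to the limit, since rotations act continuously on $\mathrm L^2$. Let $\omega\in P$ be a unit vector orthogonal to $e$, and let $\sigma$ be the reflection across $\omega^\perp$. Take a frame with $\omega_1=e$ and $\omega_2=\omega$. If we change $\omega_2$ into $-\omega_2$, the components $u_S$ are unchanged and $\Omega$ becomes $\sigma\Omega$. Both orthants have $e$ in their closure. If $2\in S$, then $u_S$ is odd under $\sigma$ and nonnegative on $\Omega\cup\sigma\Omega$, hence it is zero. Therefore $u\circ\sigma=u$. These reflections generate the stabilizer of $e$.
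\end{proof}

We say that a continuous function $u$ is \emph{coherent} in a frame if there is $s\in\Gamma$ such that, for each $S\neq\emptyset$, either $u_S\equiv0$ or $\chi_S(s)\,u_S>0$ everywhere in $\Omega$.

\begin{prop}\label{Prop:axis}
Let $u$ be continuous, non-constant, and coherent in every frame of $\R^{d+1}$. Then $u(x)=U(x\cdot e)$ for some $e\in\S^d$, and $U(z')<U(z)$ whenever $|z'|<z\le1$.
\end{prop}

\begin{proof}
Let $e$ be a maximum point of $u$. In a frame with $e\in\Omega$, and with $s$ as in the definition of coherence, we have
\[
0\ge u(se)-u(e)=2\sum_{S\,:\,\chi_S(s)=-1}|u_S(e)|\,.
\]
Hence $u_S\equiv0$ whenever $\chi_S(s)=-1$, and~\eqref{pos} holds. Lemma~\ref{Lem:axis} gives $u(x)=U(x\cdot e)$.

Let $|z'|<z<1$, $A=(z+z')/2$ and $B=(z-z')/2$. Choose a frame in which $e=\sqrt{A/z}\;\omega_1+\sqrt{B/z}\;\omega_2$, and let $\sigma$ be the reflection across $\omega_2^\perp$. Since $d\ge2$ and $z<1$, there is $x\in\Omega$ with $x_1=\sqrt{Az}$ and $x_2=\sqrt{Bz}$. Then $x\cdot e=z$ and $\sigma x\cdot e=z'$. As $e\in\overline\Omega$, Lemma~\ref{Lem:axis} shows that
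\[
U(z)-U(z')=2\sum_{S\ni2}u_S(x)\ge0\,.
\]
If equality holds, coherence implies $u\circ\sigma=u$, that is, $U(y\cdot e)=U(y\cdot\sigma e)$ for all $y\in\S^d$. Since $\sigma e\neq\pm e$ and $d\ge2$, the pairs $(y\cdot e,y\cdot\sigma e)$ fill a solid ellipse whose projections are $[-1,1]$. Then $U$ is locally constant on $(-1,1)$, a contradiction. The case $z=1$ follows because $U(1)=\max U$.
\end{proof}

Coherence will be checked with the following remark.

\begin{lemma}\label{Lem:signs}
Let $(a_j)$ be non-zero real numbers and let $(\chi_j)$ be characters of $\{-1,1\}^r$, not necessarily distinct. Assume that $a_{j_1}\cdots a_{j_l}>0$ whenever $\chi_{j_1}\cdots\chi_{j_l}=1$. Then there is $s\in\{-1,1\}^r$ such that $\chi_j(s)\,a_j>0$ for all $j$.
\end{lemma}

\begin{proof}
By assumption, $\chi_j\mapsto\operatorname{sign}a_j$ defines a homomorphism on the group generated by the $\chi_j$. As a linear form over $\mathbb Z/2\mathbb Z$, it extends to all characters. It is therefore the evaluation at some $s$.
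\end{proof}

\section{Symmetry of the minimizers of the free energy}\label{Sec:Free}

This section contains the proof of Theorem~\ref{Thm:Free}. Folding does not in general decrease the entropy of a density. We apply the idea to the potential instead, because the Legendre transform of $\mathcal S_m$ has an expansion with positive coefficients.

\medskip\noindent$\bullet$ \emph{The Legendre transform of the entropy.} For $V\in C(\S^d)$, let
\[
\mathcal P[V]:=\sup_\rho\Big(\int V\,d\rho-\mathcal S_m[\rho]\Big)\,,
\]
where $\rho$ ranges over probability measures. This functional is $1$-Lipschitz for the uniform norm, and $\mathcal P[0]=0$. If $m=1$, it is classical that $\mathcal P[V]=\log\iS{e^V}$ and that the only maximizer is proportional to $e^V\mu$. If $m<1$, we set $q:=m/(1-m)$ and
\[
\mathcal D(V,\ell):=\ell-\frac1{1-m}+\iS{\Big(\frac q{\ell-V}\Big)^q}\qquad\forall\,\ell\ge\max V\,.
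\]

\begin{lemma}\label{Lem:Legendre}
Let $m<1$. Then $\mathcal P[V]\le\mathcal D(V,\ell)$ for all $\ell\ge\max V$, with equality for some $\ell=\ell_V$. The supremum $\mathcal P[V]$ is attained. Any maximizer satisfies $\rho_{\rm ac}=(q/(\ell_V-V))^{q+1}$, and $\rho_{\rm s}$ is carried by $\{V=\ell_V\}$.
\end{lemma}

\begin{proof}
For $y>0$ and $r\ge0$ we have $\frac{r^m}{1-m}-y\,r\le(q/y)^q$, with equality only if $r=(q/y)^{q+1}$. We use this with $y=\ell-V$ and $r=\rho_{\rm ac}$, together with $\int(V-\ell)\,d\rho_{\rm s}\le0$. This gives $\int V\,d\rho-\mathcal S_m[\rho]\le\mathcal D(V,\ell)$. If $\mathcal D(V,\ell)$ is finite, equality holds exactly when $\rho$ has the stated form.

It remains to find a probability measure of this form. The function $M(\ell)=\iS{(q/(\ell-V))^{q+1}}$ is continuous and decreases to $0$ on $(\max V,\infty)$. If it takes the value $1$ there, this defines $\ell_V$. Otherwise $M(\max V)\le1$ by monotone convergence. We then take $\ell_V=\max V$ and put the missing mass at a maximum point of $V$. In both cases $\mathcal D(V,\ell_V)$ is finite by H\"older's inequality.
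\end{proof}

\noindent$\bullet$ \emph{The dual problem in a frame.} Fix a frame of $\R^{d+1}$. For a multi-index $\alpha\in\mathbb N^{d+1}$, let
\[
\varphi_\alpha(x):=\Big(c_{|\alpha|}\,\frac{|\alpha|!}{\alpha!}\Big)^{1/2}x^\alpha\,,\qquad\mbox{so that}\qquad k(x\cdot y)=\sum_\alpha\varphi_\alpha(x)\,\varphi_\alpha(y)\,.
\]
We discard the indices with $c_{|\alpha|}=0$. For a square summable real family $a=(a_\alpha)$, set $V_a:=\sum_\alpha a_\alpha\,\varphi_\alpha$. By the Cauchy--Schwarz inequality,
\[
\sum_{|\alpha|\ge j}|a_\alpha\,\varphi_\alpha(x)|\le\|a\|\,\Big(\sum_{i\ge j}c_i\Big)^{1/2}\qquad\forall\,x\in\S^d\,.
\]
So the series converges absolutely and uniformly, and $a\mapsto V_a$ is compact with values in $C(\S^d)$. Consequently
\[
\mathcal J[a]:=\mathcal P[V_a]-\tfrac12\,\|a\|^2
\]
is weakly upper semicontinuous and tends to $-\infty$ as $\|a\|\to\infty$. It therefore has a maximizer.

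For a probability measure $\rho$, let $\widehat\rho_\alpha:=\int\varphi_\alpha\,d\rho$. Then $\|\widehat\rho\,\|^2=\iint k\,d\rho\,d\rho$, and
\[
V_{\widehat\rho}(x)=\int k(x\cdot y)\,d\rho(y)
\]
\emph{does not depend on the frame}. We have the identity
\[
\int V_a\,d\rho-\mathcal S_m[\rho]-\tfrac12\,\|a\|^2=-\,\mathcal F[\rho]-\tfrac12\,\|a-\widehat\rho\,\|^2\,.
\]
Maximizing over $(a,\rho)$ in both orders, we find that $\max\mathcal J=-\inf\mathcal F$ and that $\mathcal F$ has a minimizer. Moreover, if $\rho$ is any minimizer, then $\widehat\rho$ maximizes $\mathcal J$ and $\rho$ attains the supremum $\mathcal P[V_{\widehat\rho}]$.

\begin{lemma}\label{Lem:majorant}
Let $b_\alpha=|a_\alpha|$. Then $\mathcal P[V_a]\le\mathcal P[V_b]$. If equality holds, $V_a$ is coherent in the frame.
\end{lemma}

\begin{proof}
We may assume $a\neq0$. The integral $\iS{\varphi_{\alpha_1}\cdots\varphi_{\alpha_l}}$ is positive if all entries of $\alpha_1+\dots+\alpha_l$ are even, and it is zero otherwise. Expanding the powers, we obtain
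\begin{equation}\label{moments}
\delta_l:=\iS{V_b^l}-\iS{V_a^l}\ge0\qquad\forall\,l\ge1\,.
\end{equation}
Furthermore $\delta_l=0$ if and only if $a_{\alpha_1}\cdots a_{\alpha_l}\ge0$ whenever $\alpha_1+\dots+\alpha_l$ has even entries.

If $m=1$, then $e^{\mathcal P[V_b]}-e^{\mathcal P[V_a]}=\sum_l\delta_l/l!$. If $m<1$, take $\ell=\ell_{V_b}$. For $x\in\overline\Omega$ and $s\in\Gamma$, both $|V_a(sx)|$ and $|V_b(sx)|$ are bounded by $V_b(x)\le\ell$. In particular $\ell>0$ and $\ell\ge\max V_a$. For $|t|<\ell$ we have $(q/(\ell-t))^q=\sum_l\kappa_l\,t^l$, where all $\kappa_l$ are positive. Since $(\ell-V_b)^{-q}$ is integrable on $\Omega$, we may integrate this series term by term, both for $V_a$ and for $V_b$. Lemma~\ref{Lem:Legendre} gives
\[
\mathcal P[V_b]-\mathcal P[V_a]\ge\mathcal D(V_b,\ell)-\mathcal D(V_a,\ell)=\sum_{l\ge1}\kappa_l\,\delta_l\,.
\]
In both cases the inequality follows from~\eqref{moments}, and equality forces $\delta_l=0$ for all $l$.

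In that event, we apply Lemma~\ref{Lem:signs} to the non-zero $a_\alpha$ and the characters $s\mapsto s^\alpha$. It provides $s\in\Gamma$ such that $s^\alpha a_\alpha=b_\alpha$ for all $\alpha$. Then $\chi_S(s)\,(V_a)_S$ is the sum of the terms $b_\alpha\,\varphi_\alpha$ for which $\{i:\alpha_i\mbox{ is odd}\}=S$. This sum is either identically zero or positive in $\Omega$.
\end{proof}

\noindent$\bullet$ \emph{Proof of Theorem~\ref{Thm:Free} and Corollary~\ref{Cor:Onsager}.} Existence has been shown above. Let $\rho$ be a minimizer and let $V(x)=\int k(x\cdot y)\,d\rho(y)$. In any frame, $a=\widehat\rho$ maximizes $\mathcal J$, and $b=(|a_\alpha|)$ has the same norm as $a$. So equality holds in Lemma~\ref{Lem:majorant}, and $V$ is coherent in every frame.

Recall that $\rho$ attains $\mathcal P[V]$. Thus $\rho_{\rm ac}$ is an increasing function of $V$, and $\rho_{\rm s}$ is carried by the maximum points of $V$. If $V$ is constant, then $\rho=\mu$, since in the case $m<1$ we have $\ell_V>\max V$. Otherwise Proposition~\ref{Prop:axis} applies to $V$ and gives the result. For Onsager's kernel, $V$ is even and continuous, and $\rho$ is proportional to $e^V\mu$.\qed

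\section{Optimal constants under antipodal symmetry}\label{Sec:GNS}

We now prove Theorem~\ref{Thm:GNS}. By Lemma~\ref{Lem:T}, the only term of $\mathcal Q_p$ whose behaviour under folding is unknown is $\iS{F(u)}$, where
\[
F(t):=\frac{|t|^p}{p-2}\quad\mbox{if }p\neq2\,,\qquad F(t):=t^2\log|t|\quad\mbox{if }p=2\,.
\]
For fixed $\|u\|_2$, the quantity $\mathcal E_p[u]$ is an increasing function of $\iS{F(u)}$. For every $p>1$ we have $F'''(t)=p\,(p-1)\,t^{p-3}>0$ on $(0,\infty)$.

\medskip\noindent$\bullet$ \emph{A majorant inequality.}

\begin{lemma}\label{Lem:finite}
Let $h=\sum_\chi a_\chi\,\chi$ be a nonnegative function on $G=\{-1,1\}^r$, and let $h^*=\sum_\chi|a_\chi|\,\chi$. Then
\begin{equation}\label{finite}
\sum_GF(h^*)\ge\sum_GF(h)
\end{equation}
in each of the following cases:
\[
{\rm(a)}\ \ r=2\,,\ p>1\,;\qquad{\rm(b)}\ \ r=3\,,\ 3<p<6\,;\qquad{\rm(c)}\ \ p=3\,.
\]
In case {\rm(a)} we also have $\min h^*\ge\min h$. In cases {\rm(a)} and {\rm(b)}, equality implies that $h^*$ is a translate of $h$. In case {\rm(c)}, it implies that $a_\chi\,a_{\chi'}\,a_{\chi\chi'}\ge0$ for all $\chi$, $\chi'$.
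\end{lemma}

\begin{proof}
We may assume that the mean $t$ of $h$ is positive. For a function $\Phi$ and $a\in\R^3$, let
\[
W_\Phi(t;a):=\sum_{\varepsilon\in\{-1,1\}^3,\ \varepsilon_1\varepsilon_2\varepsilon_3=1}\Phi(t+\varepsilon\cdot a)\,.
\]
This quantity is unchanged if two entries of $a$ change sign. With oriented integrals, we have
\begin{equation}\label{box}
W_\Phi(t;a)-W_\Phi(t;-a)=\int_{-a_1}^{a_1}\int_{-a_2}^{a_2}\int_{-a_3}^{a_3}\Phi'''(t+\xi_1+\xi_2+\xi_3)\,d\xi_3\,d\xi_2\,d\xi_1\,.
\end{equation}

\emph{Case} (a). Let $a\in\R^3$ be the vector of the absolute values of the three non-trivial coefficients. If their product is nonnegative, $h^*$ is a translate of $h$. Otherwise $\sum F(h)=W_F(t;-a)$, $\sum F(h^*)=W_F(t;a)$ and $\min h=t-a_1-a_2-a_3\le\min h^*$. The right-hand side of~\eqref{box} is then positive.

\emph{Case} (c). We use $|h^*|^3\ge(h^*)^3$ and $\sum_Gh^3=|G|\sum_{\chi,\chi'}a_\chi\,a_{\chi'}\,a_{\chi\chi'}$.

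\emph{Case} (b). It is enough to argue with $\Phi(y)=y_+^p$ in place of $F$. The functions $\Phi''$ and $\Phi'''$ are nonnegative and nondecreasing on $\R$, and increasing on $(0,\infty)$. We shall see that equality forces $h$ and $h^*$ to have the same moments. By expanding the powers and using Lemma~\ref{Lem:signs}, it then follows that $h^*$ is a translate of $h$.

Consider the signs of the seven non-trivial coefficients, with an arbitrary choice for those which vanish. The $16$ sign patterns $\pm(\chi(g))_{\chi\neq1}$, $g\in G$, differ pairwise in at least three places. Since $16\cdot8=2^7$, every pattern differs from one of them in at most one place. After a translation of $h$, the number of minus signs is therefore $0$, $1$, $6$ or $7$. If it is $0$, there is nothing to prove.

If it is $1$ or $6$, let $\chi$ be the character with the exceptional sign. We can write
\[
h^*=t+c\,\chi+\sum_{j=1}^3(\alpha_j+\beta_j\,\chi)\,\psi_j\,,\qquad\psi_1\psi_2\psi_3=1\,,\qquad c,\,\alpha_j,\,\beta_j\ge0\,,
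\]
where $\chi$, $\psi_1$, $\psi_2$ generate the characters. Let $a'=\alpha+\beta$ and $a''=\alpha-\beta$, and write $|a''|$ for the vector $(|a''_j|)$. Then $|a''_j|\le a'_j$ and
\[
\sum\Phi(h^*)=W_\Phi(t+c;a')+W_\Phi(t-c;a'')\,.
\]

\emph{One minus sign.} Here $\sum\Phi(h)=W_\Phi(t-c;a')+W_\Phi(t+c;a'')$, so
\[
\sum\Phi(h^*)-\sum\Phi(h)=\int_{t-c}^{t+c}\big(W_{\Phi'}(\tau;a')-W_{\Phi'}(\tau;a'')\big)\,d\tau\,.
\]
By~\eqref{box} applied to $\Phi'$, we have $W_{\Phi'}(\tau;a'')\le W_{\Phi'}(\tau;|a''|)$. On $[0,\infty)^3$, the derivative of $W_{\Phi'}(\tau;a)$ with respect to $a_1$ is
\[
\sum_\pm\Phi''\big(\tau+a_1\pm(a_2+a_3)\big)-\sum_\pm\Phi''\big(\tau-a_1\pm(a_2-a_3)\big)\,.
\]
It is nonnegative because $\Phi''$ is convex and nondecreasing, and it is positive if $\tau>0$ and $a_1>0$. The same holds for $a_2$ and $a_3$, so the integrand is nonnegative. Equality requires either $c=0$, or $|a''|=a'$ and $a''_1a''_2a''_3\ge0$. Then the difference vanishes for every $\Phi$.

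\emph{Six minus signs.} Here $\sum\Phi(h)=W_\Phi(t+c;-a')+W_\Phi(t-c;-a'')$. Let $B'=\prod_j[-a'_j,a'_j]$ and $B''=\prod_j[-|a''_j|,|a''_j|]$, and let $\eta$ be the sign of $a''_1a''_2a''_3$. By~\eqref{box}, the difference $\sum\Phi(h^*)-\sum\Phi(h)$ is equal to
\[
\int_{B'}\Phi'''(t+c+\xi_1+\xi_2+\xi_3)\,d\xi+\eta\int_{B''}\Phi'''(t-c+\xi_1+\xi_2+\xi_3)\,d\xi\,.
\]
This is nonnegative, since $B''\subset B'$ and $\Phi'''$ is nondecreasing. In the first integral the argument is nonnegative, because $t+c-a'_1-a'_2-a'_3$ is a value of $h$. So equality requires either that $B'$ has zero volume, or that $c=0$, $B''=B'$ and $\eta=-1$. Again the difference then vanishes for every $\Phi$.

\emph{Seven minus signs.} Normalize $t=1$. Then $h=1-v$ and $h^*=1+v$, where $v$ has nonnegative coefficients. Their sum is at most $1$, since $h\ge0$ at the identity of $G$. The mean $M_j$ of $v^j$ is the sum of the products $|a_{\chi_1}\cdots a_{\chi_j}|$ over non-trivial characters such that $\chi_1\cdots\chi_j=1$.

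Let $j$ be odd. The characters which occur an odd number of times in such a relation form a set of odd cardinality, with product $1$. This cardinality is not $1$. It is not $5$ either, because the product of all seven characters is $1$. So it is $3$ or $7$, and three of the factors have product $1$. This proves that
\[
M_1=0\qquad\mbox{and}\qquad0\le M_j\le\binom j3\,M_3\quad\mbox{for odd }j\ge3\,.
\]
Set $\theta=p-3\in(0,3)$. Since $\binom pj\binom j3=\binom p3\binom\theta{j-3}$, the mean of $(1+v)^p-(1-v)^p$ is
\[
2\sum_{j\ \rm odd}\binom pj\,M_j\ge2\,\binom p3\,M_3\,(1-N_\theta)\,,
\]
where $N_\theta$ is the sum of $|\binom\theta i|$ over the even $i$ such that $\binom\theta i<0$. If $\theta<1$, then $N_\theta<\sum_{i\ge1}|\binom\theta i|=1$. If $1\le\theta\le2$, then $N_\theta=0$. If $2<\theta<3$, only the indices $i\ge4$ contribute, and $|\binom\theta i|\le|\binom{\theta-2}{i-2}|$ gives $N_\theta<1$ again. The inequality follows. Equality requires $M_3=0$, and then all odd moments of $v$ vanish.
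\end{proof}

Assume that $u\ge0$ is invariant under $(-1,\dots,-1)\in\Gamma$. For $x\in\Omega$, the map $h(s)=u(sx)$ is a function on $G=\Gamma/\{\pm1\}$, which has rank $r=n-1$, and $h^*(s)=\T u(sx)$. We integrate~\eqref{finite} over $\Omega$ and use Lemma~\ref{Lem:T}. For non-constant $u$, this gives
\begin{equation}\label{foldQ}
\mathcal Q_p[\T u]\le\mathcal Q_p[u]
\end{equation}
if $\dim P=3$, or if $P=\R^{d+1}$ and~\eqref{range} holds.

\medskip\noindent$\bullet$ \emph{Existence of optimizers.} Fix $e\in\S^d$.

\begin{lemma}\label{Lem:existence}
Let $X\subset\mathrm H^1(\S^d)$ be a closed subspace of even functions. Assume that it is stable under $u\mapsto|u|$ and contains the even functions of $x\cdot e$. Then $\inf_X\mathcal Q_p<2\,(d+1)$. The set $\mathcal O_X$ of nonnegative minimizers with $\|u\|_2=1$ is non-empty and compact in $\mathrm L^2$.
\end{lemma}

\begin{proof}
The function $Y=(x\cdot e)^2-\frac1{d+1}$ satisfies $-\Delta Y=2\,(d+1)\,Y$ and
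\[
\iS{Y^3}=\frac{8\,d\,(d-1)}{(d+1)^3\,(d+3)\,(d+5)}>0\,.
\]
The strict inequality follows from the expansion
\[
\mathcal E_p[1+\varepsilon Y]=\varepsilon^2\,\|Y\|_2^2+\frac{p-1}3\,\varepsilon^3\iS{Y^3}+O(\varepsilon^4)\,.
\]

Let $(u_j)$ be a minimizing sequence with $u_j\ge0$ and $\|u_j\|_2=1$. Since $p<2^*$, we have $\mathcal E_p[u_j]\le\varepsilon\,\|\nabla u_j\|_2^2+C_\varepsilon$ for any $\varepsilon>0$. So $(u_j)$ is bounded in $\mathrm H^1$. A subsequence converges to some $u\in X$, weakly in $\mathrm H^1$ and strongly in $\mathrm L^\gamma$ for all $\gamma<2^*$. If $u$ is not constant, then $u\in\mathcal O_X$.

Otherwise $\mathcal E_p[u_j]\to0$, and hence $\|\nabla u_j\|_2\to0$. Up to a constant factor, $u_j=1+\varepsilon_jv_j$ with $\varepsilon_j\to0$, $\iS{v_j}=0$ and $\|\nabla v_j\|_2=1$. The remainder in the second order expansion of $F(1+y)$ is bounded by $C\,(|y|^\gamma+|y|^{\gamma'})$ for some $\gamma,\gamma'\in(2,2^*)$. Thus $\mathcal E_p[1+\varepsilon_jv_j]=\varepsilon_j^2\,\|v_j\|_2^2+o(\varepsilon_j^2)$. Since $v_j$ is even with zero mean, we get $\liminf\mathcal Q_p[u_j]\ge2\,(d+1)$, a contradiction. Compactness follows by applying this argument to sequences in $\mathcal O_X$.
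\end{proof}

This proves the first assertions of Theorem~\ref{Thm:GNS}.

\medskip\noindent$\bullet$ \emph{Identification of the constant.} Let $g(x)=\exp(x\cdot e)$. Consider a subspace $P\ni e$ and a space $X$ as above. Assume that, in every frame of $P$, the space $X$ is stable under $\T$ and~\eqref{foldQ} holds for its nonnegative elements. We claim that \emph{any maximizer $u$ of $\iS{g\,u}$ on $\mathcal O_X$ is invariant under the isometries of $P$ which fix $e$}.

Take a frame with $e\in\Omega$, and let $e_i>0$ be the coordinates of $e$. Then
\[
g_S(x)=\prod_{i\in S}\sinh(e_i\,x_i)\prod_{i\notin S}\cosh(e_i\,x_i)>0\quad\mbox{in }\Omega\,.
\]
By~\eqref{foldQ}, $|\T u|$ belongs to $\mathcal O_X$. Therefore
\[
0\ge\iS{g\,(|\T u|-u)}\ge\iS{g\,(\T u-u)}=2^n\sum_S\int_\Omega g_S\,(|u_S|-u_S)\,d\mu\,.
\]
Hence~\eqref{pos} holds, and the claim follows from Lemma~\ref{Lem:axis}.

Under~\eqref{range}, we take $P=\R^{d+1}$ and for $X$ the space of all even functions. We obtain an axially symmetric optimizer, so $\Lambda(p,d)=\lambda(p,d)$.

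To prove (ii), let $(y_1,\dots,y_{d+1})$ be orthonormal coordinates with $y_1=x\cdot e$. For $2\le j<l\le d+1$, let $P_{jl}$ be the coordinate subspace of $(y_1,y_j,y_l)$. Let $X_{jl}$ be the space of even functions which are also even in each $y_i$, $i\notin\{1,j,l\}$. These functions are invariant under $-\mathrm{Id}$ on $P_{jl}$, so the claim applies to $(P_{jl},X_{jl})$.

Let $u$ maximize $\iS{g\,u}$ on $\mathcal O_{X_{23}}$. By the claim, $u$ is even in $y_2$ and in $y_3$, so it belongs to every $X_{jl}$. The permutations of $y_2,\dots,y_{d+1}$ exchange these spaces and preserve $\mathcal Q_p$ and $g$. Hence $u$ belongs to every $\mathcal O_{X_{jl}}$ and maximizes $\iS{g\,u}$ there. It is thus invariant under the rotations of all planes $(y_j,y_l)$, and depends only on $y_1$. This proves (ii).

\medskip\noindent$\bullet$ \emph{Symmetry of all optimizers.} Assume~\eqref{range}. A nonnegative optimizer with $\|u\|_p=1$ solves
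\begin{equation}\label{EL}
-\,\Delta u=\frac\Lambda p\,F'(u)-\kappa\,u\,,
\end{equation}
where $\Lambda=\Lambda(p,d)$, $\kappa=\Lambda/(p-2)$ if $p\neq2$, and $\kappa=\Lambda/2$ if $p=2$. The equation is subcritical, so $u$ is of class $C^2$. If $p\ge2$, then $u>0$ by the strong maximum principle; for $p=2$ we use the version of~\cite{Vazquez}, which covers the nonlinearity $u\log u$. Applying this to $|u|$, we see that for $p\ge2$ every optimizer is positive up to a sign.

Let $u$ be a positive optimizer with $\|u\|_p=1$. Fix a frame of $\R^{d+1}$ and set $v=\T u$. By~\eqref{foldQ}, $v$ is an optimizer, $\|v\|_p=1$, and equality holds in~\eqref{finite} at every point of $\Omega$. Moreover $\delta:=\min v$ is positive. For $p\ge2$ this is because $v$ is an optimizer with positive mean, and for $d=2$ it follows from case (a) of Lemma~\ref{Lem:finite}. So $v$ solves~\eqref{EL}.

Let $S\neq\emptyset$ have even cardinality. We show that
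\begin{equation}\label{coop}
\big(F'(v)\big)_S\ge-\,C\,v_S\quad\mbox{in }\Omega
\end{equation}
for some constant $C$. This is clear at points where $v_S>\delta/2$, since $F'(v)$ is bounded. At any other point $x\in\Omega$, let
\[
h_\tau:=\tau\,\chi_S+\sum_{S'\neq S}v_{S'}(x)\,\chi_{S'}\,,\qquad\phi(\tau):=\frac1{|G|}\sum_GF(h_\tau)\,.
\]
For $0\le\tau\le v_S(x)$ we have $\delta/2\le h_\tau\le\max v+\delta$, so $|\phi''(\tau)|\le C$. For small $\tau>0$, Lemma~\ref{Lem:finite} applied to $h_{-\tau}$ gives $\phi(\tau)\ge\phi(-\tau)$, whence $\phi'(0)\ge0$. Since $(F'(v))_S(x)=\phi'(v_S(x))$, this proves~\eqref{coop}.

By~\eqref{EL} and~\eqref{coop}, the function $v_S=|u_S|$ satisfies $-\Delta v_S+C'\,v_S\ge0$ in the connected set $\Omega$. By the strong maximum principle, each $u_S$ either vanishes identically or has a strict constant sign in $\Omega$.

If $d=2$, or if $d=3$ and $p>3$, the equality case of Lemma~\ref{Lem:finite} at one point of $\Omega$ shows that $u$ is coherent. If $p=3$, equation~\eqref{EL} gives
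\[
-\,\Delta v_S+\Lambda\,v_S=\Lambda\sum_{\chi_{S'}\chi_{S''}=\chi_S}v_{S'}\,v_{S''}\,.
\]
Hence the characters $\chi_S$ such that $u_S\not\equiv0$ form a group. By the equality case (c), the sign of $u_S$ in $\Omega$ is a homomorphism on this group, and Lemma~\ref{Lem:signs} shows again that $u$ is coherent. Since the frame was arbitrary, Proposition~\ref{Prop:axis} applies. This completes the proof of Theorem~\ref{Thm:GNS}.\qed

\section*{Concluding remarks and open problems}

Theorem~\ref{Thm:Free} has no restriction on the dimension, but we have proved $\Lambda(p,d)=\lambda(p,d)$ only in the range~\eqref{range}. In particular the logarithmic Sobolev inequality for even functions is covered on $\S^2$, and remains open for $d\ge3$. The restriction comes from Lemma~\ref{Lem:finite}, which is false for $r\ge3$ and $p<3$. Indeed, let $\chi_1$, $\chi_2$, $\chi_3$ be independent characters and
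\[
h=1+\varepsilon\,(\chi_1+\chi_2+\chi_3-\chi_1\chi_2\chi_3)\,.
\]
The functions $h-1$ and $h^*-1$ have the same first three moments. Their fourth moments are $16\,\varepsilon^4$ and $64\,\varepsilon^4$, while $F''''(1)<0$. We nevertheless expect that $\Lambda(p,d)=\lambda(p,d)$ in all cases. By Theorem~\ref{Thm:GNS}~(ii), it would be enough to find one optimizer with $d-2$ orthogonal hyperplanes of symmetry.

The constant $\lambda(p,d)$ is determined by an ordinary differential equation, and we do not know a closed formula for it. It is an upper bound for the optimal constant in~\eqref{GNS} under the condition $\iS{x\,|u|^p}=0$ considered in~\cite{DEL}. We do not know whether the two constants coincide for $p<2^*$.

For Onsager's functional, Corollary~\ref{Cor:Onsager} reduces the study of global minimizers to an integral equation in one variable. Uniqueness of the non-constant minimizer up to rotations is still open. So is the symmetry of local minimizers, about which our method gives no information.

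\begin{thebibliography}{99}

\bibitem{Ball} J.M.~Ball, \emph{Axisymmetry of critical points for the Onsager functional}, Philos. Trans. Roy. Soc. A 379 (2021), 20200110.

\bibitem{Beckner} W.~Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. 138 (1993), 213--242.

\bibitem{BVV} M.-F.~Bidaut-V\'eron and L.~V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. 106 (1991), 489--539.

\bibitem{BLS} L.~Bugiera, E.~Lenzmann and J.~Sok, \emph{On symmetry and uniqueness of ground states for linear and nonlinear elliptic PDEs}, SIAM J. Math. Anal. 54 (2022).

\bibitem{DEL} J.~Dolbeault, M.J.~Esteban and M.~Loss, \emph{Interpolation inequalities on the sphere: linear vs.\ nonlinear flows}, Ann. Fac. Sci. Toulouse Math. 26 (2017), 351--379.

\bibitem{FS} I.~Fatkullin and V.~Slastikov, \emph{Critical points of the Onsager functional on a sphere}, Nonlinearity 18 (2005), 2565--2580.

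\bibitem{Griffiths} R.B.~Griffiths, \emph{Correlations in Ising ferromagnets. I}, J. Math. Phys. 8 (1967), 478--483.

\bibitem{GLWY} C.~Gui, T.~Li, J.~Wei and Z.~Ye, \emph{A positive answer to the generalized Chang--Yang conjecture on $\S^N$}, arXiv:2608.13497.

\bibitem{GM} C.~Gui and A.~Moradifam, \emph{The sphere covering inequality and its applications}, Invent. Math. 214 (2018), 1169--1204.

\bibitem{HL} G.H.~Hardy and J.E.~Littlewood, \emph{Notes on the theory of series (XIX): a problem concerning majorants of Fourier series}, Quart. J. Math. 6 (1935), 304--315.

\bibitem{KR} R.F.~Kayser and H.J.~Ravech\'e, \emph{Bifurcation in Onsager's model of the isotropic-nematic transition}, Phys. Rev. A 17 (1978), 2067--2072.

\bibitem{LS} E.~Lenzmann and J.~Sok, \emph{A sharp rearrangement principle in Fourier space and symmetry results for PDEs with arbitrary order}, Int. Math. Res. Not. (2021).

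\bibitem{LZZ} H.~Liu, H.~Zhang and P.~Zhang, \emph{Axial symmetry and classification of stationary solutions of Doi--Onsager equation on the sphere with Maier--Saupe potential}, Commun. Math. Sci. 3 (2005), 201--218.

\bibitem{Onsager} L.~Onsager, \emph{The effects of shape on the interaction of colloidal particles}, Ann. New York Acad. Sci. 51 (1949), 627--659.

\bibitem{Rothaus} O.S.~Rothaus, \emph{Diffusion on compact Riemannian manifolds and logarithmic Sobolev inequalities}, J. Funct. Anal. 42 (1981), 102--109.

\bibitem{Schoenberg} I.J.~Schoenberg, \emph{Positive definite functions on spheres}, Duke Math. J. 9 (1942), 96--108.

\bibitem{Vazquez} J.L.~V\'azquez, \emph{A strong maximum principle for some quasilinear elliptic equations}, Appl. Math. Optim. 12 (1984), 191--202.

\bibitem{Vollmer} M.A.C.~Vollmer, \emph{Critical points and bifurcations of the three-dimensional Onsager model for liquid crystals}, Arch. Ration. Mech. Anal. 226 (2017), 851--922.

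\bibitem{WYY1} J.~Wei, Z.~Yan and Z.~Ye, \emph{On Dolbeault's conjecture}, arXiv:2610.14359.

\bibitem{WYY2} J.~Wei, Z.~Yan and Z.~Ye, \emph{Sharp Aubin inequalities on $\S^n$}, arXiv:2610.23069.

\end{thebibliography}

\end{document}
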